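\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\OO}{{\mathcal O}}
\newcommand{\EE}{{\mathcal E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\uc}{\operatorname{uc}}
\newcommand{\coker}{\operatorname{coker}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\newtheorem*{rems}{Remarks}

\begin{document}

\title[Ulrich complexity of hypersurfaces]
{Polynomial growth of the Ulrich complexity of hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that in characteristic zero every hypersurface of degree $d$ in
$\PP^n$ supports an Ulrich sheaf of rank at most $d^{c}$, where $c$ depends
only on $n$. Since a general hypersurface requires rank of order at least
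$d^{n/2-1}$, the Ulrich complexity grows polynomially in the degree for every
$n\ge 3$. The same upper bound holds for complete intersections and for
representations of generalized Clifford algebras.
\end{abstract}

\maketitle

\section{Introduction}

It is a classical fact that a general form $f$ of degree $d$ in $n+1$
variables is a determinant of linear forms when $n\le 2$, and that for
$n\ge 3$ this fails as soon as $d\ge 4$ (see Dickson~\cite{Di}). Some power
of $f$, however, is always such a determinant. By the work of
Childs~\cite{Ch} and of Backelin and Herzog~\cite{BH}, one can find a square
matrix $A$ of linear forms and a matrix $B$ of forms such that
\begin{equation}\label{ulrich}
\det A=f^r,\qquad AB=f\cdot I
\end{equation}
for some $r\ge 1$. The cokernel of $A$ is then an \emph{Ulrich sheaf} of rank
$r$ on the hypersurface $f=0$. Following Bl\"aser, Eisenbud and
Schreyer~\cite{BES}, the least possible $r$ is called the \emph{Ulrich
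complexity} of $f$ and is denoted by $\uc(f)$.

Eisenbud, Schreyer and Weyman asked in~\cite{ESW} whether every projective
variety supports an Ulrich sheaf, and what the smallest rank of such a sheaf
is. The first question has recently been answered in the negative (see the
survey~\cite{An}). The second one is open even for hypersurfaces. Small ranks
are well understood. For example, a general surface in $\PP^3$ has an Ulrich
bundle of rank two exactly when $d\le 15$ (see~\cite{Be}). But for fixed
$n\ge 3$ and large $d$ the known estimates are very far apart. Counting
parameters gives a lower bound of order $d^{n/2-1}$ for a general form. The
constructions of \cite{Ch,BH,HUB,BES} write $f$ as a sum of $s$ products of
linear forms and take a tensor product over the summands, so the rank they
produce is exponential in $s$. For a general form $s$ is at least of order
$d^{n-1}$. All upper bounds in characteristic zero that we know of are, for
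this reason, exponential in a power of $d$.

We show that the true growth is polynomial. Let us call a square matrix $T$
of linear forms a \emph{root} of a form $f$ of degree $d$ if $T^d=f\cdot I$.
Set
$$c_n=(n+3)\cdot 120^n.$$

\begin{thm}\label{main}
Let $f$ be a nonzero form of degree $d$ in $n+1$ variables over an
algebraically closed field of characteristic zero. Then $f$ has a root whose
size is divisible by $d$ and does not exceed $d^{c_n}$.
\end{thm}

\begin{cor}\label{growth}
Every such form satisfies $\uc(f)\le d^{c_n-1}$. For a general form one has
$$\frac{d^{\,n/2-1}}{\sqrt{(n+1)!}}\le \uc(f)\le d^{\,c_n-1}.$$
\end{cor}

The theorem also gives Ulrich sheaves of polynomial rank on complete
intersections, and on hypersurface sections of any variety that has an Ulrich
sheaf. We do not determine the optimal exponent, and we have made no attempt
to minimize the constant $120$.

The main step of the proof is an inhomogeneous statement. If $g$ is
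\emph{any} form of degree $\delta$, then a scalar matrix $g\cdot I$ of size
polynomial in $\delta$ is a product of $120\delta$ square matrices whose
entries have degree at most one. What matters is that the number of factors
is linear in $\delta$. After homogenizing, we can then factor
$\ell^{d-\delta}g$ into linear matrices, where $\ell$ is a linear form and
$\delta$ is a fixed fraction of $d$. Every form of degree $d$ is a sum of a
bounded number of such terms, so the tensor product construction has to be
applied only a bounded number of times.

The inhomogeneous factorization handles many copies of $g$ at once, at a cost
per copy much lower than the cost of a single copy. This principle is
familiar in complexity theory from the amortized and catalytic branching
programs of Potechin~\cite{Po} and of Cook and Mertz~\cite{CM}, and the
cancellation of unwanted terms by elementary matrices goes back to Ben-Or and
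Cleve~\cite{BC}. We do not use the results of these papers. In our setting
the saving comes from an iterated commutator in the Weyl algebra.

Section~\ref{affine} explains how to write an iterated commutator as a short
product of matrices of degree one. In Section~\ref{scalar} we use this to
factor scalar matrices. Theorem~\ref{main} is proved in Section~\ref{roots},
and its consequences for Ulrich sheaves are collected in
Section~\ref{sheaves}.
\medskip

\noindent
{\em Conventions.\/}
The ground field $k$ is algebraically closed of characteristic zero. We fix
$n\ge 1$ and set $S=k[x_0,\ldots,x_n]$. The space of forms of degree $d$ is
denoted by $S_d$. A matrix over $S$ is \emph{linear} if its entries lie in
$S_1$, \emph{affine} if they lie in $S_0+S_1$, and \emph{constant} if they
lie in $k$. We write $\ad_N(\Psi)=N\Psi-\Psi N$.

\section{Products of affine matrices}\label{affine}

\subsection{Hessenberg matrices}

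Let $L\ge 1$. We say that a square matrix over $S$ has \emph{length at most
$L$} if it is a product of $L$ affine square matrices. This property is
preserved by transposition, by multiplication by constant matrices on either
side, and by direct sum with an identity matrix. Length is subadditive under
products.

Consider matrices made of $D\times D$ square blocks of a fixed size, where
$D\ge 2$. Let $e_j$ be the block column with $I$ in position $j$ and zeros
elsewhere, and set $e_{D+1}=0$. We call $H=(H_{ij})$ a \emph{Hessenberg
matrix} if $H_{j+1,j}=I$ and $H_{ij}=0$ for $i>j+1$. In other words,
\begin{equation}\label{hess}
He_j=e_{j+1}+\sum_{i\le j}e_iH_{ij},\qquad 1\le j\le D.
\end{equation}
For $0\le i<D$ the column $H^ie_1$ has $I$ in position $i+1$ and zeros below
it. Hence the Krylov matrix
$$U(H)=(e_1,\ He_1,\ \ldots,\ H^{D-1}e_1)$$
is block upper triangular with identity blocks on the diagonal.

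The next two lemmas concern the standard passage from a Hessenberg matrix to
a companion matrix (see~\cite{GLR} for the general theory). We need to keep
track of the number of affine factors involved.

\begin{lem}\label{krylov}
If $H$ is an affine Hessenberg matrix, then $U(H)$ has length at most $D-1$.
\end{lem}

\begin{proof}
The matrix $B=(e_1,He_1,He_2,\ldots,He_{D-1})$ is affine and block upper
triangular. Let $U_r$ and $B_r$ be the upper left corners of $U(H)$ and $B$
consisting of $r\times r$ blocks. We claim that
$$U_r=B_r\cdot\begin{pmatrix}I&0\\0&U_{r-1}\end{pmatrix},
\qquad 2\le r\le D.$$
The first column of each side is $e_1$. For $1\le i<r$ write
$H^{i-1}e_1=\sum_{j<r}e_jv_j$. Then column $i+1$ of the right-hand side is
$\sum_{j<r}He_jv_j=H^ie_1$, as required. Since $U_1=I$, the lemma follows by
induction on $r$.
\end{proof}

\begin{lem}\label{companion}
Let $H$ be an affine Hessenberg matrix such that $H^De_1=e_1\Gamma$ for some
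square matrix $\Gamma$ over $S$. Then $\Gamma^{\oplus D}$ has length at most
$3D$.
\end{lem}

\begin{proof}
Set $U=U(H)$. The hypothesis gives $H^DU=U\cdot\Gamma^{\oplus D}$, that is,
$$\Gamma^{\oplus D}=U^{-1}H^DU.$$
In view of Lemma~\ref{krylov}, it suffices to show that $U^{-1}$ has length
at most $D-1$.

Let $p=e_D^t$, and let $O$ be the matrix with block rows
$p,pH,\ldots,pH^{D-1}$. We have $pH^ie_1=0$ for $0\le i\le D-2$ and
$pH^{D-1}e_1=I$. For $D\le i\le 2D-2$ we get
$pH^ie_1=pH^{i-D}e_1\Gamma=0$. Therefore $OU=J$, where $J$ is the permutation
matrix reversing the order of the blocks, and so $U^{-1}=JO$.

The matrix $H'=JH^tJ$ is again affine and Hessenberg, and $U(H')=JO^t$. By
Lemma~\ref{krylov}, the matrix $O$ has length at most $D-1$, and hence so
does $U^{-1}$.
\end{proof}

\subsection{Iterated commutators}

\begin{prop}\label{commutator}
Let $\delta\ge 1$. Let $N$ be a linear square matrix with $N^{3\delta}=0$,
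and let $\Psi$ and $C$ be constant matrices of the same size. Set
$$\Gamma=C+\ad_N^{\delta}(\Psi).$$
Then $\Gamma^{\oplus 5\delta}$ has length at most $15\delta$.
\end{prop}

\begin{proof}
Let $D=5\delta$. We will construct a matrix $H$ to which
Lemma~\ref{companion} applies.

Set $\lambda_j=1$ for $1\le j\le\delta$ and for $4\delta<j\le D$. The Taylor
polynomial of degree $3\delta$ of $(1-X)^{-2\delta}$ has constant term $1$,
so we can write it as $\prod_{j=\delta+1}^{4\delta}(1-\lambda_jX)$ with
$\lambda_j\in k$. Then $\prod_{j=1}^D(1-\lambda_jX)\equiv 1$ modulo
$X^{3\delta}$. Since $N^{3\delta}=0$, it follows that
\begin{equation}\label{diagonal}
\prod_{j=1}^D(t-\lambda_jN)=t^D,
\end{equation}
where $t$ is a central variable.

Let $H$ be the Hessenberg matrix with diagonal blocks $H_{jj}=\lambda_jN$,
with
$$H_{1,D}=C,\qquad
H_{b+1,\,4\delta+b}=(-1)^b\binom{\delta}{b}\Psi\quad(0\le b\le\delta),$$
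and with all other blocks above the diagonal equal to zero. It is affine.

For a polynomial $Q=\sum_i t^iQ^{(i)}$ with matrix coefficients, put
$\langle Q\rangle=\sum_iH^ie_1Q^{(i)}$. Then
$\langle tQ\rangle=H\langle Q\rangle$, and
$\langle QM\rangle=\langle Q\rangle M$ for every matrix $M$ over $S$. Define
$Q_0=I$ and
\begin{equation}\label{recursion}
Q_j=Q_{j-1}(t-H_{jj})-\sum_{i<j}Q_{i-1}H_{ij},\qquad 1\le j\le D.
\end{equation}
By \eqref{hess} and induction, $\langle Q_j\rangle=e_{j+1}$. In particular,
$\langle Q_D\rangle=0$.

Unwinding \eqref{recursion}, we obtain
$$Q_D=\prod_{j=1}^D(t-\lambda_jN)
-\sum_{i<j}Q_{i-1}H_{ij}\prod_{l>j}(t-\lambda_lN).$$
A nonzero term of the sum has $i\le\delta+1$ and $j\ge 4\delta$. The first
$\delta$ columns of $H$ have no nonzero blocks above the diagonal, so in such
a term $Q_{i-1}=(t-N)^{i-1}$. Also $\lambda_l=1$ for $l>j$. Using
\eqref{diagonal}, we get
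$$Q_D=t^D-C-\sum_{b=0}^{\delta}\binom{\delta}{b}
(N-t)^b\,\Psi\,(t-N)^{\delta-b}.$$
The last sum equals $\ad_{N-t}^{\delta}(\Psi)$, which is
$\ad_N^{\delta}(\Psi)$ because $t$ is central. Thus $Q_D=t^D-\Gamma$, and the
relation $\langle Q_D\rangle=0$ reads $H^De_1=e_1\Gamma$. Now apply
Lemma~\ref{companion}.
\end{proof}

\section{Factorization of scalar matrices}\label{scalar}

\subsection{A truncated module over the Weyl algebra}

A commutator has trace zero, so $\ad_N^{\delta}(\Psi)$ cannot be a nonzero
scalar matrix. It can, however, be an arbitrary scalar of degree $\delta$ on
a quarter of the space.

\begin{lem}\label{weyl}
Let $g\in S_\delta$, where $\delta\ge 1$. There exist an integer $s$ with
$1\le s\le\delta(9\delta)^n$, a linear matrix $N$ and a constant matrix
$\Psi$, both of size $4s$, such that $N^{3\delta}=0$ and
$$\ad_N^{\delta}(\Psi)=\begin{pmatrix}g\cdot I_s&0\\0&G'\end{pmatrix}$$
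for some matrix $G'$ of size $3s$.
\end{lem}

\begin{proof}
Let $u_0,\ldots,u_n$ be new variables. On $S[u_0,\ldots,u_n]$ consider the
$S$-linear operators
$$\widetilde N=\sum_{i=0}^nx_i\frac{\partial}{\partial u_i},\qquad
\widetilde\Psi=\text{multiplication by }\frac{g(u)}{\delta!}.$$
The commutator of $\widetilde N$ with multiplication by a polynomial $h$ is
multiplication by $\widetilde N(h)$. Since
$\widetilde N^{\delta}(g(u))=\delta!\,g(x)$, we have
\begin{equation}\label{heisenberg}
\ad_{\widetilde N}^{\delta}(\widetilde\Psi)=
\sum_{b=0}^{\delta}(-1)^{\delta-b}\binom{\delta}{b}
\widetilde N^{b}\,\widetilde\Psi\,\widetilde N^{\delta-b}=g(x).
\end{equation}

Let $P_e\subset k[u_0,\ldots,u_n]$ be the space of forms of degree $e$. Set
$$W=\bigoplus_{(2n-1)\delta\le e<(2n+2)\delta}P_e,\qquad
W^0=\bigoplus_{2n\delta\le e<(2n+1)\delta}P_e,\qquad s=\dim W^0.$$
Let $N$ and $\Psi$ be the operators on $S\otimes W$ obtained by applying
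$\widetilde N$ and $\widetilde\Psi$ and then discarding the components that
lie outside $S\otimes W$. In the monomial basis $N$ is linear and $\Psi$ is
constant. Since $N$ lowers the $u$-degree and $W$ occupies $3\delta$
consecutive degrees, we have $N^{3\delta}=0$.

Each operator $N^b\Psi N^{\delta-b}$ preserves the $u$-degree. Starting from
degree $e$, it passes only through degrees between $e-\delta$ and $e+\delta$.
If $P_e\subset W^0$, all of these degrees occur in $W$, so nothing is
discarded. By \eqref{heisenberg}, the operator $\ad_N^{\delta}(\Psi)$ acts on
$S\otimes W^0$ as $g(x)$. It also preserves the sum of the remaining graded
pieces.

It remains to estimate the dimensions. We have $\dim P_e=\binom{e+n}{n}$,
which increases with $e$, and for $e\ge 2n\delta$
$$\frac{\dim P_{e+\delta}}{\dim P_e}
=\prod_{i=1}^n\Bigl(1+\frac{\delta}{e+i}\Bigr)
\le\Bigl(1+\frac1{2n}\Bigr)^n<2.$$
Hence $\dim W\le s+s+2s$. Adding a summand on which $N$ and $\Psi$ act as
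zero, we make the size exactly $4s$. Finally, for $e<(2n+1)\delta$ we have
$e+n\le 3n\delta$. Since $n!\ge(n/3)^n$, this gives
$\dim P_e\le(3n\delta)^n/n!\le(9\delta)^n$, and so $s\le\delta(9\delta)^n$.
\end{proof}

\subsection{Main construction}

To get rid of the block $G'$ we double the space. The constant matrix $C$ of
Proposition~\ref{commutator} then lets us place $G'$ in a unipotent block,
where it can be cancelled.

\begin{thm}\label{factorization}
Let $g\in S_\delta$, where $\delta\ge 1$. Then for some $m$ with
$1\le m\le 40\delta^2(9\delta)^n$ the matrix $g\cdot I_m$ has length at most
$120\delta$.
\end{thm}

\begin{proof}
Take $s$, $N$ and $\Psi$ from Lemma~\ref{weyl} and set
$G=\ad_N^{\delta}(\Psi)$. Let $\Pi$ be the projector onto the first $s$
coordinates of $k^{4s}$. Consider the two matrices of size $8s$
$$\Gamma_{\pm}=\begin{pmatrix}I-\Pi&\pm\Pi\\ \pm G&I-\Pi\end{pmatrix}
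=\begin{pmatrix}I-\Pi&\pm\Pi\\ 0&I-\Pi\end{pmatrix}
+\ad_{N\oplus N}^{\delta}\begin{pmatrix}0&0\\ \pm\Psi&0\end{pmatrix}.$$
By Proposition~\ref{commutator}, both matrices
$\Gamma_{\pm}^{\oplus 5\delta}$ have length at most $15\delta$.

After a permutation of coordinates, the same for both signs, $\Gamma_{\pm}$
becomes
$$\pm\begin{pmatrix}0&I_s\\ g\cdot I_s&0\end{pmatrix}\ \oplus\
\begin{pmatrix}I_{3s}&0\\ \pm G'&I_{3s}\end{pmatrix}.$$
So $\Gamma_+\Gamma_-$ becomes $(-g\cdot I_{2s})\oplus I_{6s}$. Put
$\Delta=(g\cdot I_{2s})\oplus I_{6s}$. Since $\Delta$ differs from
$\Gamma_+\Gamma_-$ by constant factors, $\Delta^{\oplus 5\delta}$ has length
at most $30\delta$.

The matrix $g\cdot I_{8s}$ is a product of four conjugates of $\Delta$ by
permutation matrices. Therefore $g\cdot I_m$ has length at most $120\delta$
for $m=40\delta s$.
\end{proof}

\subsection{Homogeneous form of the result}

A \emph{linear factorization of size $m$} of a form $f\in S_d$ is an identity
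$A_1\cdots A_d=f\cdot I_m$ with linear $m\times m$ matrices $A_j$.

\begin{cor}\label{atom}
Let $d\ge 1$ and $0\le\delta\le d/120$. For every nonzero $\ell\in S_1$ and
every $g\in S_\delta$, the form $\ell^{d-\delta}g$ has a linear factorization
of size at most $d^{n+2}$.
\end{cor}

\begin{proof}
For $\delta=0$ there is a factorization of size one. Let $\delta\ge 1$, and
write $g\cdot I_m=A_1\cdots A_{120\delta}$ with affine matrices $A_j$, as in
Theorem~\ref{factorization}. The matrix $\ell\cdot A_j(x/\ell)$ is obtained
from $A_j$ by multiplying its constant part by $\ell$, so it is linear. The
product of these matrices is
$$\ell^{120\delta}g(x/\ell)\cdot I_m=\ell^{119\delta}g\cdot I_m.$$
Now append $d-120\delta$ factors equal to $\ell\cdot I_m$. The size satisfies
$m\le 40\delta^2(9\delta)^n\le d^{n+2}$.
\end{proof}

\section{Roots of forms}\label{roots}

\subsection{Sums of factorizations}

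The following lemma is the construction of \cite{Ch} and \cite{BH}. We
include the proof in order to record the size.

\begin{lem}\label{sum}
Suppose that nonzero forms $f_1,\ldots,f_q\in S_d$ have linear factorizations
of sizes $m_1,\ldots,m_q$. Then $f_1+\ldots+f_q$ has a root of size
$\prod_{i=1}^q dm_i$.
\end{lem}

\begin{proof}
Let $A_1\cdots A_d=f_i\cdot I$. The $A_j$ are invertible over the field of
fractions of $S$, so every cyclic permutation of this product also equals
$f_i\cdot I$. Take $d$ copies of $S^{m_i}$ indexed by the residues modulo
$d$, and let $T_i$ be the operator on their direct sum that maps copy $j+1$
to copy $j$ by $A_j$. Then $T_i^d=f_i\cdot I$.

Fix a primitive $d$-th root of unity $\zeta$, and let $Z_i$ act on copy $j$
as $\zeta^j$. We have $Z_i^d=I$ and $T_iZ_i=\zeta Z_iT_i$. The linear
matrices
$$\Theta_i=Z_1\otimes\ldots\otimes Z_{i-1}\otimes T_i\otimes
I\otimes\ldots\otimes I$$
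satisfy $\Theta_i^d=f_i\cdot I$ and $\Theta_i\Theta_j=\zeta\Theta_j\Theta_i$
for $i<j$. If $XY=\zeta YX$, then $(X+Y)^d=X^d+Y^d$, because the intermediate
Gaussian binomial coefficients vanish at $\zeta$. By induction on $q$, the
matrix $\Theta_1+\ldots+\Theta_q$ is a root of $f_1+\ldots+f_q$.
\end{proof}

\subsection{Decomposition of a form}

For $a=(a_1,\ldots,a_n)\in k^n$ set
$$\ell_a=x_0+a_1x_1+\ldots+a_nx_n.$$

\begin{prop}\label{cover}
Let $\Lambda\subset k$ be a set of $K$ elements, and assume that
$0\le\delta\le d<K(\delta+1)$. Then
$$S_d=\sum_{a\in\Lambda^n}\ell_a^{\,d-\delta}S_\delta.$$
\end{prop}

This statement is dual to the following well-known fact, a special case of
the Schwartz--Zippel lemma with multiplicities (see~\cite{DKSS}).

\begin{lem}\label{grid}
Let $\mu\ge 0$. If a polynomial $P\in k[y_1,\ldots,y_n]$ of degree less than
$K\mu$ has multiplicity at least $\mu$ at every point of $\Lambda^n$, then
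$P=0$.
\end{lem}

\begin{proof}
The cases $n=1$ and $\mu=0$ are clear, and we use induction on $n+\mu$. For
each $c\in\Lambda$ the restriction of $P$ to the hyperplane $y_n=c$ vanishes
by the induction hypothesis. Hence $P=P'\cdot\prod_{c\in\Lambda}(y_n-c)$. The
polynomial $P'$ has degree less than $K(\mu-1)$ and multiplicity at least
$\mu-1$ at every point of $\Lambda^n$. Thus $P'=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{cover}]
Let $\varphi$ be a linear functional on $S_d$ that vanishes on the sum.
Consider the polynomial $P(y)=\varphi(\ell_y^{\,d})$, which has degree at
most $d$. For a multi-index $\beta$ with $|\beta|\le\delta$, the derivative
$\partial^{\beta}P(a)$ is a multiple of
$$\varphi\bigl(\ell_a^{\,d-|\beta|}x_1^{\beta_1}\cdots x_n^{\beta_n}\bigr).$$
This is zero for $a\in\Lambda^n$, since the argument of $\varphi$ lies in
$\ell_a^{\,d-\delta}S_\delta$. Lemma~\ref{grid} with $\mu=\delta+1$ gives
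$P=0$. The coefficients of $P$ are nonzero multiples of the values of
$\varphi$ on the monomials of degree $d$, so $\varphi=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}

Let $\delta=\lfloor d/120\rfloor$ and $\Lambda=\{1,\ldots,120\}$. Then
$d<120(\delta+1)$, and Proposition~\ref{cover} allows us to write
$$f=\sum_{a\in\Lambda^n}\ell_a^{\,d-\delta}g_a,\qquad g_a\in S_\delta.$$
The number of nonzero summands is at least one and at most $120^n$. By
Corollary~\ref{atom}, each of them has a linear factorization of size at most
$d^{n+2}$. Lemma~\ref{sum} now gives a root of $f$ whose size is divisible by
$d$ and is at most $(d^{n+3})^{120^n}=d^{c_n}$.
\qed

\section{Ulrich sheaves}\label{sheaves}

\subsection{Hypersurfaces}

We can now prove Corollary~\ref{growth}. Let $T$ be a root of $f$ of size
$rd\le d^{c_n}$. Then $(\det T)^d=f^{rd}$, so $\det T=\epsilon f^r$ for a
root of unity $\epsilon$. Choose $c\in k$ with $c^{rd}\epsilon=1$. The
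matrices $A=cT$ and $B=c^{-1}T^{d-1}$ satisfy \eqref{ulrich}. Hence
$\uc(f)\le r\le d^{c_n-1}$.

The lower bound is the usual count of parameters (cf.~\cite{Di,BES}). Linear
matrices of size $rd$ form a space of dimension $(n+1)r^2d^2$, and the map
$f\mapsto f^r$ has finite fibers. So the forms with $\uc(f)=r$ lie in a
closed subset of $S_d$ of dimension at most $(n+1)r^2d^2$. Only finitely many
$r$ make this number smaller than $\dim S_d$. For a general $f$ we therefore
have
$$(n+1)\uc(f)^2d^2\ge\binom{d+n}{n}\ge\frac{d^n}{n!},$$
which is the required inequality.
\qed

\subsection{Hypersurface sections}

Recall that a coherent sheaf $\EE$ on $\PP^n$ with support of dimension $e$
is an Ulrich sheaf if $H^*(\EE(-j))=0$ for $1\le j\le e$. Such a sheaf has
trivial push-forward under a finite linear projection of its support to
$\PP^e$ (see \cite[Prop.\ 2.1]{ESW}). In particular, it is Cohen--Macaulay
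of pure dimension $e$, and its Hilbert polynomial is
$\mu(\EE)\binom{t+e}{e}$ for a positive integer $\mu(\EE)$. If $\EE$ is a
sheaf of rank $r$ on an integral subvariety $X$ of dimension $e$, then
$\mu(\EE)=r\deg X$.

Combining Theorem~\ref{main} with the restriction argument of Herzog, Ulrich
and Backelin~\cite{HUB}, we get the following result.

\begin{prop}\label{section}
Let $\EE$ be an Ulrich sheaf on a subscheme $Y\subset\PP^n$, with support of
dimension $e\ge 1$. Let $f\in S_d$, $d\ge 1$, be a form that does not vanish
on any component of this support. Then the scheme $Y\cap\{f=0\}$ carries an
Ulrich sheaf $\EE'$ with support of dimension $e-1$ and with
$$\mu(\EE')\le d^{c_n}\mu(\EE).$$
\end{prop}

\begin{proof}
Let $T$ be a root of $f$ of size $m\le d^{c_n}$. Since $\EE$ is pure,
multiplication by $f$ is injective on it. As $T^d=f\cdot I$, the map defined
by $T$ is injective too, and we obtain an exact sequence
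$$0\longrightarrow\EE(-1)^{\oplus m}\stackrel{T}{\longrightarrow}
\EE^{\oplus m}\longrightarrow\EE'\longrightarrow 0$$
in which $\EE'$ is annihilated by $f$. The Hilbert polynomial of $\EE'$ is
$m\mu(\EE)\binom{t+e-1}{e-1}$, and the long exact sequence shows that
$H^*(\EE'(-j))=0$ for $1\le j\le e-1$.
\end{proof}

\begin{cor}
Every integral complete intersection $X\subset\PP^n$ supports an Ulrich sheaf
of rank at most $(\deg X)^{c_n-1}$. If $X$ is smooth, this sheaf is a vector
bundle.
\end{cor}

\begin{proof}
Start with $\OO_{\PP^n}$ and apply Proposition~\ref{section} to the equations
of $X$ one at a time. The resulting sheaf has $\mu\le(\deg X)^{c_n}$. A
Cohen--Macaulay sheaf with full support on a smooth variety is locally free.
\end{proof}

\begin{rems}
1. A root of $f$ is the same thing as a representation of the generalized
Clifford algebra of $f$, the algebra with generators $\xi_0,\ldots,\xi_n$ and
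relations $(\sum a_i\xi_i)^d=f(a)$ for all $a\in k^{n+1}$. So
Theorem~\ref{main} says that this algebra has a nonzero representation of
dimension at most $d^{c_n}$. By the correspondence of Van den Bergh~\cite{VdB},
it also says that the cyclic cover $t^d=f$ of $\PP^n$ carries a nonzero
sheaf, namely $\coker(t-T)$, whose push-forward to $\PP^n$ is trivial of rank
at most $d^{c_n}$.

2. The exponent $c_n$ is exponential in $n$ only because of the number of
summands in Proposition~\ref{cover}. Comparing $\dim S_d$ with
$\dim S_\delta$ shows that for large $d$ roughly $(d/\delta)^n$ summands are
necessary. To bring $c_n$ down to a polynomial in $n$ by this method, one
would need a version of Theorem~\ref{factorization} in which the number of
factors is close to $\delta$. We do not know whether such a version holds.
\end{rems}

\end{document}
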